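# Size and scaling limit of random surfaces with the area action

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider maps $X$ from the vertices of the regular triangulation of a torus into $\mathbb R^D$, $D\ge3$, with weight $\exp\{-\mathrm{Area}(X)\}$. The action of this lattice Nambu–Goto string is neither convex nor coercive. Gross predicted in 1984 that the mean square size of the surface is logarithmic in the number of vertices, but even the finiteness of the partition function has rested on simulations. We prove that the partition function is finite, that edge lengths have moments exactly below order $4D-5$, uniformly in the volume, and that the logarithmic law holds. Every infinite-volume limit scales, in each ergodic component, to $D$ independent Gaussian free fields.

## 1. Introduction

The most direct way to choose a surface at random is to weight it by the exponential of minus its area. This is the Euclidean path integral of the Nambu–Goto string. In its lattice version one fixes a triangulation, places the vertices at points $X_x\in\mathbb R^D$, pins one of them and considers the measure

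$$\frac1Z\exp\Big\{-\sum_T\mathrm{Area}\big(X(T)\big)\Big\}\prod_x dX_x,\tag{1.1}$$

where $T$ runs over the triangles.

It is not clear that (1.1) can be normalized. The action vanishes whenever all vertices lie on a line, however far apart they are. A single vertex can also move to distance $R$ at bounded cost if its neighbors stay within $1/R$ of a line through it. Such *spikes* can occur at a third of the vertices at once, or on top of one another, and only entropy opposes them.

Gross [13] argued that on a regular triangulation with $N$ vertices the mean square size of the surface grows like $\log N$. Billoire, Gross and Marinari [6] simulated the model. The rigorous results that followed were negative. Ambjørn, Durhuus and Fröhlich [2] proved that spikes make $Z$ infinite for a class of triangulations, and make high moments of the size infinite for every triangulation. Attention then moved to the Gaussian action. Durhuus and Jonsson [11] note that the regular triangulations escape this divergence of $Z$, and that simulations indicate that $Z$ is finite for them. We know of no proof of this, or of Gross's prediction.

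The measure (1.1) is a vector-valued gradient field, and convergence to the Gaussian free field (GFF) is known for several classes of such fields. Naddaf and Spencer [16] and Giacomin, Olla and Spohn [12] treated uniformly convex potentials. Biskup and Spohn [8] treated the Gaussian mixtures of Biskup and Kotecký [7]. Armstrong and Wu [3] covered the continuous solid-on-solid model, and Buchholz, Cotar and Schweiger [9] a large class of nonconvex potentials. These works concern scalar fields. Vector-valued nonconvex fields have been analyzed at low temperature by renormalization [1]. In all these settings the energy penalizes large gradients. The area does not, and it has no small parameter, since the temperature can be scaled away.

Here we show that (1.1) is well defined on all large regular tori, that it obeys Gross's law, and that its infinite-volume limits scale to the GFF. The results hold for every $D\ge3$.

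The weight (1.1) is a mixture of centered Gaussians in any *one* coordinate of $X$ when the others are held fixed. As in [7, 8], we treat the mixing variables as a random environment and eventually homogenize it. Our environment is matrix-valued and degenerate, and it contains the other coordinates, so most of the work lies in controlling it. The Gaussian structure lets us cut a hexagon out of the surface at a cost polynomial in the edge lengths along the cut. We choose the cut adaptively, in the manner of Ruelle's superstability estimates [17]. The integral over the detached hexagon is then bounded by power counting in sectors, as for Feynman integrals [14]. A related problem with flat directions, the convergence of Yang–Mills matrix integrals, was solved by Austing and Wheater [4].

Section 2 states the results. Section 3 introduces the Gaussian representation, proves the cutting estimate and states the bound for a detached hexagon. The theorems are derived from these in Section 4. The power counting is independent of the rest and is postponed to Section 5. Section 6 lists what remains open.

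## 2. Main results

### 2.1. Area measures

We draw the triangular lattice on $\mathbb Z^2$ by joining $x$ to $x\pm(1,0)$, $x\pm(0,1)$ and $x\pm(1,1)$. A function on the vertices is identified with its extension that is affine on each triangle. We orient the edges in a translation-invariant way and write $\nabla_e$ for the increment along $e$. If $X$ takes values in $\mathbb R^D$, the image of a triangle $T$ has area

$$a_T:=\tfrac12|\partial_1X\wedge\partial_2X|.$$

On the torus $\mathbb T_L:=\mathbb Z^2/L\mathbb Z^2$ let $S:=\sum_Ta_T$ and

$$P_L(dX):=\frac1{Z_L}\,\mathrm e^{-S(X)}\prod_{x\ne0}dX_x,\qquad X_0=0.$$

We only consider increments of $X$, so the choice of the pinned vertex is immaterial. Throughout, $D\ge3$ is fixed. The letters $c,C$ denote positive constants that depend only on $D$ and, where one is present, on a moment exponent $p$.

**Theorem 2.1 (Stability and spikes).** *There is $L_0$ such that $\mathrm e^{-CL^2}\le Z_L\le \mathrm e^{CL^2}$ for all $L\ge L_0$. For every edge $e$,*

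$$\limsup_{L\to\infty}E_L|\nabla_eX|^p<\infty\qquad\text{if }0<p<4D-5,$$

*while $E_L|\nabla_eX|^p=\infty$ for all $L\ge L_0$ if $p\ge4D-5$.*

**Theorem 2.2 (Logarithmic law).** *For $L\ge L_0$ and $x,y\in\mathbb T_L$ at graph distance $d(x,y)$,*

$$c\log\big(1+d(x,y)\big)\le E_L|X_x-X_y|^2\le C\log\big(1+d(x,y)\big).$$

*In particular, with $N=L^2$, the mean square size $N^{-2}\sum_{x,y}E_L|X_x-X_y|^2$ lies between $c\log N$ and $C\log N$.*

### 2.2. Scaling limit

By Theorem 2.1, the laws of the increments under $P_L$, extended periodically to $\mathbb Z^2$, are tight. We call any weak limit point as $L\to\infty$ an *infinite-volume area measure*. Such a measure is invariant under lattice shifts and under $O(D)$. Let $\mathscr I$ be the $\sigma$-field of shift-invariant events.

For $f=(f_1,\dots,f_D)$ with $f_k\in C_c^\infty(\mathbb R^2)$ and $\int f_k=0$, set

$$X_\varepsilon(f):=\sum_{k=1}^D\int f_k(y)\,X^k(y/\varepsilon)\,dy.$$

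This depends only on the increments of $X$.

**Theorem 2.3 (Scaling to the GFF).** *Let $\mu$ be an infinite-volume area measure. There is an $\mathscr I$-measurable, almost surely positive definite $2\times2$ matrix $q$ such that, for every $f$ as above and along every sequence $\varepsilon\downarrow0$,*

$$E_\mu\big(\mathrm e^{iX_\varepsilon(f)}\,\big|\,\mathscr I\big)\longrightarrow\exp\Big\{-\frac12\sum_{k=1}^D\big(f_k,(-Q)^{-1}f_k\big)\Big\}\qquad\mu\text{-a.s.},$$

*where $Q:=\sum_{i,j}q_{ij}\partial_i\partial_j$. Thus, in each ergodic component, the coordinates of $X$ scale to independent Gaussian free fields with the same covariance.*

**Remarks 2.4.**

1. The restriction $D\ge3$ is necessary. For $D=2$ the noncompact group $SL_2(\mathbb R)$ preserves both $S$ and Lebesgue measure, so $Z_L=\infty$.
2. The divergence of high moments is the spike mechanism of [2]. Theorem 2.1 says that no combination of spikes produces a worse exponent than a single one.
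3. The limit in Theorem 2.3 is the Gaussian string on a flat worldsheet with the conformal structure given by $q$. We do not prove that $q$ is deterministic or isotropic; see Section 6.

## 3. Extended area measures

### 3.1. Coupling to a Gaussian field

We use the identity

$$\mathrm e^{-a}=\int_0^\infty \mathrm e^{-\kappa a^2/2}\,\gamma(d\kappa),\qquad \gamma(d\kappa):=(2\pi)^{-1/2}\kappa^{-3/2}\mathrm e^{-1/(2\kappa)}\,d\kappa,\tag{3.1}$$

valid for $a\ge0$. We *extend* a law of $X$ by attaching to the triangles variables $\kappa_T$ that are independent given $X$, with laws $\mathrm e^{a_T-\kappa a_T^2/2}\gamma(d\kappa)$. The extension is denoted by the same symbol.

Write $X=(\phi,Y)$, where $\phi=X^1$ and $Y$ takes values in $\mathbb R^{D-1}$. Let $\mathscr F$ be generated by the $\kappa$'s and the increments of $Y$. Define symmetric $2\times2$ matrices $A_T$ and quadratic forms by

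$$\xi\cdot A_T\xi:=\tfrac12\kappa_T|\xi_1\partial_2Y-\xi_2\partial_1Y|^2,\qquad \mathcal E_T(\psi):=\int_T\nabla\psi\cdot A_T\nabla\psi,\qquad\mathcal E:=\sum_T\mathcal E_T.$$

The matrix $A_T$ is positive definite when the triangle $Y(T)$ is nondegenerate, which holds almost everywhere because $D\ge3$. Moreover,

$$\kappa_Ta_T^2=\mathcal E_T(\phi)+\tfrac14\kappa_T|\partial_1Y\wedge\partial_2Y|^2.\tag{3.2}$$

So, once we know that $Z_L<\infty$, the field $\phi$ is centered Gaussian under $P_L$ given $\mathscr F$. For a linear functional $\ell$ that vanishes on constants, the conditional variance of $\ell(\phi)$ is

$$V(\ell):=\sup_\psi\{2\ell(\psi)-\mathcal E(\psi)\}=\sup_\psi\frac{\ell(\psi)^2}{\mathcal E(\psi)}.\tag{3.3}$$

The inverses $A_T^{-1}$ are not integrable enough for our purposes, so we use resistances of larger regions. Let $H_n(x)$ be the ball of radius $n$ about $x$, so that

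$$H_n:=H_n(0)=\{x:|x_1|,|x_2|,|x_1-x_2|\le n\}.$$

Radii will always satisfy $n\ge n_0:=1000D$ and, on the torus, $n\le L/4$. For an edge $e$ with initial vertex $x$, put

$$r_n(e):=\sup\Big\{(\nabla_e\psi)^2:\sum_{T\subset H_n(x)}\mathcal E_T(\psi)\le1\Big\},\qquad R_e:=\inf_n n^3r_n(e).$$

Directly from these definitions,

$$(\nabla_e\psi)^2\le CR_e\sum_T\frac{\mathcal E_T(\psi)}{(1+d(x,T))^{3}}.\tag{3.4}$$

The weights are summable in two dimensions. Summing over $e$, and then using the Cauchy–Schwarz inequality, we get

$$\sum_e\frac{(\nabla_e\psi)^2}{R_e}\le C\mathcal E(\psi),\qquad V\Big(\sum_eh_e\nabla_e\Big)\le C\sum_eh_e^2R_e.\tag{3.5}$$

### 3.2. Cutting out a hexagon

We record edge lengths on a logarithmic scale:

$$t_e:=\lceil\log(2+|\nabla_eX|)\rceil\ge1,\qquad\Theta_n(x):=\sum_{e\subset H_n(x)}t_e,\qquad\Theta_n:=\Theta_n(0).$$

The unnormalized measure of a hexagon with free boundary is

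$$\nu_n:=\prod_{T\subset H_n}\mathrm e^{-\kappa_Ta_T^2/2}\gamma(d\kappa_T)\prod_{x\in H_n\setminus\{0\}}dX_x.$$

We do not yet know that $Z_L<\infty$. For $\delta\in(0,1]$, we therefore let $P_L^\delta$ be the probability measure with action $S+\delta\sum_e|\nabla_eX|^2$, and $Z_L^\delta$ its partition function.

**Lemma 3.1 (Cutting).** *Let $G\ge0$ depend only on the increments and the $\kappa$'s in $H_n$. For all $b\ge0$, uniformly in $L$ and $\delta$,*

$$E_L^\delta\big(G;\ \Theta_{n+1}-\Theta_n\le b\big)\le \mathrm e^{Cb+Cn^3}\,\nu_n(G).$$

*If $Z_L<\infty$, the same holds for $\delta=0$.*

*Proof.* Let $O:=\mathbb T_L\setminus H_n$, let $\partial\subset O$ be the boundary cycle of $H_{n+1}$, and pin $X$ at a vertex $o$ of $\partial$. Let $F$ be the product of the Boltzmann factors of all triangles and edges with all their vertices in $O$. For positive numbers $u=(u_e)_{e\in\partial}$, define

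$$I(u):=\int F\,\exp\Big\{-\sum_{e\in\partial}u_e|\nabla_eX|^2\Big\}\prod_{x\in O\setminus\{o\}}dX_x.$$

We claim that

$$I(u)\le I(u')\prod_{e\in\partial}(u'_e/u_e)^{D/2}\qquad\text{whenever }u\le u'.\tag{3.6}$$

To prove this, we raise $u_e$ for one edge and one coordinate at a time. Insert (3.1) and fix the $\kappa$'s and the other coordinates. By (3.2), the remaining integral is proportional to $\det(M+u_evv^{\mathsf T})^{-1/2}$ for a positive definite matrix $M$ and a vector $v$. The determinant is affine in $u_e$ with nonnegative coefficients, so it increases by at most the factor $u_e'/u_e$. This gives (3.6).

Call the edges of $H_{n+1}$ that are not edges of $H_n$ the *collar*. There are at most $2^b$ choices for the values $t_e$ on the collar with sum at most $b$. Fix one, and bound the unnormalized integral as follows.

- Discard the Boltzmann factors that involve both $O$ and $H_n$, and the $\delta$-terms in $H_n$.
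- Use one collar edge to confine the position of $H_n$ relative to $O$ to a set of volume $C\mathrm e^{Db}$.
- For $e\in\partial$, bound the indicator of $|\nabla_eX|\le \mathrm e^{t_e}$ by $\exp\{1-\mathrm e^{-2t_e}|\nabla_eX|^2\}$.

The result is at most $\mathrm e^{Cb+Cn}\,\nu_n(G)\,I((\mathrm e^{-2t_e})_{e\in\partial})$.

To bound $Z_L^\delta$ from below, restrict each $X_x$, $x\in H_n$, to the unit ball about $X_o$. Every edge of $H_{n+1}$ then has length at most $2+\sum_{e\in\partial}|\nabla_eX|$. The part of the action not included in $F$ is thus at most $Cn^2+Cn^3\sum_{e\in\partial}|\nabla_eX|^2$. Hence $Z_L^\delta\ge \mathrm e^{-Cn^2}I(u')$ with $u'\equiv Cn^3$.

By (3.6), the ratio of the two values of $I$ is at most $\mathrm e^{Db+Cn\log n}$, which proves the bound. The case $\delta=0$ follows by monotone convergence. ∎

The second input is a bound for the detached hexagon, which we prove in Section 5.

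**Proposition 3.2 (Free hexagon).** *Let $0<p<4D-5$. There is $\theta>0$ such that, for all $n\ge n_0$ and every edge $e$ at the origin,*

$$\nu_n\big(\mathrm e^{pt_e+\theta\Theta_n}\big)\le \mathrm e^{Cn^3}.$$

## 4. Proof of main results

### 4.1. Regularity estimates

**Proposition 4.1.** *Let $0<p<4D-5$ and let $L$ be large enough, depending on $p$. Then $Z_L<\infty$ and $E_L|\nabla_eX|^p\le C$. Moreover, for each edge $e$ there is a random radius $n_*$, possibly infinite, such that*

$$P_L(n_*=\infty)\le \mathrm e^{-L},\qquad E_L\Big(n_*+\big(n_*^3r_{n_*}(e)\big)^{p/2};\ n_*<\infty\Big)\le C.\tag{4.1}$$

*Proof.* Let $e$ start at the origin and choose $p'\in(p,4D-5)$. Under $\nu_n$, the increment $\nabla_e\phi$ is conditionally centered Gaussian with variance $r_n(e)$. Hence $\nu_n(r_n(e)^{p'/2})\le C\nu_n(|\nabla_eX|^{p'})$. Put

$$G_n:=1+|\nabla_eX|^p+r_n(e)^{p/2}.$$

Proposition 3.2, applied with $p'$, and Hölder's inequality give $\nu_n(G_n;\Theta_n=k)\le \mathrm e^{Cn^3-2ck}$.

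Call $H_n(x)$ *isolated* if $\Theta_{n+1}(x)\le(1+\eta)\Theta_n(x)$. We fix $\eta>0$ so small that Lemma 3.1, with $b=\eta k$, yields

$$E_L^\delta\big(G_n;\ H_n\text{ isolated},\ \Theta_n=k\big)\le \mathrm e^{Cn^3-ck}.\tag{4.2}$$

We first bound $\Theta:=\sum_{e'\subset\mathbb T_L}t_{e'}$. By averaging, every configuration has a center $x$ with $\Theta_{\lceil L/8\rceil}(x)\ge c\Theta$. For large $L$, some $H_n(x)$ with $L/8\le n\le L/4$ is isolated, since otherwise $\Theta\ge(1+\eta)^{L/8-1}c\,\Theta>\Theta$. A union bound over $x$ and $n$ in (4.2) gives

$$P_L^\delta(\Theta\ge k)\le \mathrm e^{CL^3-ck}.\tag{4.3}$$

Thus there is $k_L$, independent of $\delta$, with $Z_L^\delta\le2\,\mathrm{Vol}\{\Theta\le k_L\}$. Letting $\delta\downarrow0$ shows that $Z_L<\infty$. Consequently (4.2) and (4.3) also hold for $\delta=0$.

Let $n_*$ be the least $n\in[n_0,L/4]$ for which $H_n$ is isolated, with $n_*=\infty$ if there is none. On $\{n_*=n\}$ we have $\Theta_n\ge(1+\eta)^{n-n_0}$. Therefore

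$$E_L(G_n;\ n_*=n)\le C\exp\{Cn^3-c(1+\eta)^{n-n_0}\},$$

which is summable against every power of $n$.

On $\{n_*=\infty\}$ we have $\Theta\ge(1+\eta)^{L/4-n_0}t_e$. So for large $L$ the quantity $pt_e$ is an arbitrarily small fraction of $\Theta$, and $\Theta$ is exponentially large in $L$. Then (4.3) gives $E_L(\mathrm e^{pt_e};n_*=\infty)\le \mathrm e^{-L}$. All the claims follow. ∎

For the rest of the paper we fix

$$\alpha:=\tfrac{22}{15},\qquad\beta:=\tfrac{10}3,\qquad\alpha':=\tfrac{\alpha}{\alpha-1}=\tfrac{22}7.$$

What matters is that $2\alpha<D$, $2\beta<4D-5$ and $\alpha'<\beta$ for all $D\ge3$. We take $L_0$ so that Proposition 4.1 holds with $p=2\beta$ for $L\ge L_0$.

**Lemma 4.2.** *For $L\ge L_0$ we have $E_L|A_T|^\alpha\le C$. Moreover, the probability that $Y(T)$ has area less than $s$ tends to zero as $s\downarrow0$, uniformly in $L$.*

*Proof.* For a vertex $v$, let $M_v$ be the total length of the six edges that encircle $v$. The action is $M_v$-Lipschitz in $X_v$. Given the other vertices, the density of any $k$-dimensional orthogonal projection of $X_v$ therefore has an $M_v$-Lipschitz logarithm. Since it integrates to one, this density is at most $CM_v^k$.

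Let $T=\{x,y,v\}$. Applying the density bound at $y$ shows that $|Y_y-Y_x|$ is unlikely to be small. Applying it at $v$, with $k=D-2$, shows that $Y_v$ is unlikely to be close to the line through $Y_x$ and $Y_y$. The $M$'s are tight, so this proves the second claim.

From (3.1) we get $E_L(\kappa_T^\alpha|X)\le C(1+a_T^{1-2\alpha})$. For $a_T\le1$ this is a direct integration, and for $a_T>1$ we use that the conditional law of $\kappa_T$ is stochastically decreasing in $a_T$. Hence

$$E_L|A_T|^\alpha\le C\sum_{e\subset T}E_L\big(|\nabla_eX|^{2\alpha}(1+a_T^{1-2\alpha})\big).$$

If $v$ is the vertex opposite to $e$, then $a_T=\frac12|\nabla_eX|\,h$, where $h$ is the distance from $X_v$ to the line through the other two vertices. Since $2\alpha-1<D-1$, the density bound with $k=D-1$ shows that the conditional mean of $h^{1-2\alpha}$ is at most $CM_v^{2\alpha-1}$. Thus

$$E_L\big(|\nabla_eX|^{2\alpha}a_T^{1-2\alpha}\big)\le CE_L\big(|\nabla_eX|\,M_v^{2\alpha-1}\big),$$

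which is bounded by Proposition 4.1. ∎

### 4.2. Size of the surface

*Proof of Theorem 2.1.* Confining all vertices to the unit ball gives $Z_L\ge \mathrm e^{-CL^2}$. Let $g$ be the density under which the increments along a spanning tree are independent standard Gaussian vectors. Nonnegativity of relative entropy and Proposition 4.1 give

$$\log Z_L\le-E_LS-E_L\log g\le CL^2.$$

The moment bound for $p<4D-5$ is part of Proposition 4.1.

For the divergence, let $e$ join $0$ to $v$. Restrict to configurations in which $|X_v|=R\ge1$, all other vertices lie in the unit ball, and the five remaining neighbors of $v$ lie within $1/R$ of the line $\mathbb RX_v$. All areas are then bounded, so

$$E_L|\nabla_eX|^p\ge c(L)\int_1^\infty R^{p}\,R^{-5(D-1)}\,R^{D-1}\,dR.$$

The integral diverges for $p\ge4D-5$. ∎

*Proof of Theorem 2.2.* Let $V$ be the variance (3.3) for $\ell(\psi)=\psi_x-\psi_y$. By rotation invariance, $E_L|X_x-X_y|^2=D\,E_LV$. We use the standard fact that the effective resistance $\mathcal R$ between $x$ and $y$, for unit conductances on $\mathbb T_L$, is comparable to $\log(1+d(x,y))$.

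Choose a deterministic $\psi$ with $\ell(\psi)=1$ and $\sum_e(\nabla_e\psi)^2=1/\mathcal R$. Jensen's inequality and Lemma 4.2 give

$$E_LV\ge1/E_L\mathcal E(\psi)\ge c\,\mathcal R.$$

For the upper bound, write $\ell=\sum_eh_e\nabla_e$, where $h$ is the unit current flow, so that $\sum_eh_e^2=\mathcal R$. Let $\mathcal B$ be the event that $n_*=\infty$ for some edge. By (3.5) and (4.1), $E_L(V;\mathcal B^c)\le C\mathcal R$. Also $P_L(\mathcal B)\le3L^2\mathrm e^{-L}$ and $E_LV^2\le E_L|X_x-X_y|^4\le CL^4$. Hence $E_L(V;\mathcal B)\le C$. ∎

### 4.3. Scaling limit

Fix an infinite-volume area measure $\mu$. The law of $\kappa_T$ depends continuously on $a_T$, so the extension of $\mu$ is the weak limit of the extensions of $P_L$ along the same subsequence. We regard $A$ as the matrix field on $\mathbb R^2$ equal to $A_T$ on $T$.

**Lemma 4.3.** *Under $\mu$, every $A_T$ is almost surely positive definite, $E_\mu|A_T|^\alpha<\infty$ and $E_\mu R_e^\beta<\infty$.*

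*Proof.* The first two claims follow from Lemma 4.2. By the first, each $r_n(e)$ is a $\mu$-a.e. continuous function of the configuration. By (4.1), the $E_L$-expectation of

$$\Big(M\wedge\min_{n_0\le n\le N}n^3r_n(e)\Big)^\beta$$

is at most $C+M^\beta(C/N+\mathrm e^{-L})$. Let $L$, $N$ and $M$ tend to infinity in this order. ∎

Put $p_0:=2\beta/(\beta+1)<2$. Its Sobolev exponent in the plane is $2\beta$. Let $B\subset\mathbb R^2$ be a square and let $u=\psi(\cdot/\varepsilon)$ for a lattice function $\psi$. Hölder's inequality and (3.5) give

$$\|\nabla u\|_{L^{p_0}(B)}^2\le C\Big(\varepsilon^2\sum_eR_e^\beta\Big)^{1/\beta}\mathcal E(\psi),$$

where the sum is over the edges of the triangles that meet $B/\varepsilon$. By the ergodic theorem and the Sobolev inequality, almost surely and for all $\varepsilon\le1$,

$$\|\nabla u\|^2_{L^{p_0}(B)}+\|u-\bar u_B\|^2_{L^{2\beta}(B)}\le C_B\,\mathcal E(\psi).\tag{4.4}$$

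Here $\bar u_B$ is the mean of $u$ on $B$, and $C_B$ is random but independent of $\psi$ and $\varepsilon$.

**Lemma 4.4.** *Under $\mu$, given $\mathscr F$, the increments of $\phi$ are centered Gaussian. For finitely supported $\ell$ vanishing on constants, the variance of $\ell(\phi)$ is $V(\ell)$, with the supremum in (3.3) taken over all $\psi$ of finite energy.*

*Proof.* Define $V_n^-$ by restricting the supremum in (3.3) to functions supported in $H_n$. Define $V_n^+$ by keeping only the triangles of $H_n$ in $\mathcal E$. On a large torus the conditional variance lies between these two numbers. Both are local, $\mathscr F$-measurable and $\mu$-a.e. continuous. Testing against nonnegative bounded continuous local functions of the $\kappa$'s and $Y$, we obtain in the limit

$$\mathrm e^{-V_n^+/2}\le E_\mu\big(\mathrm e^{i\ell(\phi)}\,\big|\,\mathscr F\big)\le \mathrm e^{-V_n^-/2}.$$

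As $n\to\infty$, $V_n^-$ increases to the supremum over finitely supported $\psi$. On the other hand, $V_n^+$ decreases to the supremum over $\psi$ of finite energy. Indeed, the maximizers have bounded energy, so their increments converge along a subsequence, and Fatou's lemma applies.

It remains to show that finitely supported functions are dense in the energy norm. Let $\mathcal E(\psi)<\infty$ and $u:=\psi(\cdot/\varepsilon)$. Take a smooth $\zeta$ with $0\le\zeta\le1$, equal to one near the origin and supported in the interior of a square $B$. The lattice function $\psi_\varepsilon(x):=\zeta(\varepsilon x)(\psi(x)-\bar u_B)$ satisfies, for small $\varepsilon$,

$$\mathcal E(\psi_\varepsilon)\le2\mathcal E(\psi)+C\int_B|A(y/\varepsilon)|\,|u-\bar u_B|^2\,dy.$$

This stays bounded, by (4.4), the ergodic theorem and $\alpha'<\beta$. The increments of $\psi_\varepsilon$ converge pointwise to those of $\psi$, and hence weakly in the energy space. A weakly dense subspace is dense, so the two suprema agree. ∎

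The next statement is a homogenization result. Its proof follows the classical method [15], with moment conditions used as in [5, 10]. We give it in full because our lower bound (3.4) on the energy is not pointwise.

**Proposition 4.5.** *There is a shift-invariant, almost surely positive definite matrix $q=q(A)$ with the following property. Let $f\in C_c^\infty(\mathbb R^2)$ satisfy $\int f=0$, and let $V_\varepsilon$ be the variance (3.3) for $\ell(\psi)=\int f(y)\psi(y/\varepsilon)\,dy$. Then $V_\varepsilon\to(f,(-Q)^{-1}f)$ almost surely.*

*Proof.* By ergodic decomposition we may assume that $A$ is ergodic. Write $F^\varepsilon:=F(\cdot/\varepsilon)$ for any field $F$. For $u=\psi^\varepsilon$ we have $\mathcal E(\psi)=\int\nabla u\cdot A^\varepsilon\nabla u$. Recall also that

$$(f,(-Q)^{-1}f)=\sup_u\Big\{2\int fu-\int\nabla u\cdot q\nabla u\Big\},\tag{4.5}$$

where $u$ may range either over $C_c^\infty(\mathbb R^2)$ or over all functions with $\nabla u\in L^2$.

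*The matrix $q$.* Consider the Hilbert space of stationary vector fields that are constant on triangles, with inner product

$$\langle v,v'\rangle:=E\int_{[0,1]^2}v\cdot Av'.$$

Let $\mathscr G$ be the closure of the gradients of bounded stationary lattice functions $\chi$. Let $\hat e_1,\hat e_2$ be the coordinate vectors and let $v_i$ be the element of least norm in $\hat e_i+\mathscr G$. Put $q_{ij}:=\langle v_i,v_j\rangle$ and $J_i:=Av_i$.

Since $v_i\perp\mathscr G$, the field $J_i$ has mean $q\hat e_i$, and almost surely

$$\int J_i\cdot\nabla\psi=0\qquad\text{for all finitely supported lattice functions }\psi.\tag{4.6}$$

The bound $|J_i|^2\le|A|\,v_i\cdot Av_i$ shows that $J_i\in L^{2\alpha/(\alpha+1)}$. The conjugate of this exponent is $2\alpha'$.

For $\psi(x)=\xi\cdot x+\chi(x)$, the mean of $\nabla_e\psi$ is $\xi\cdot e$. So (3.4) and the Cauchy–Schwarz inequality give

$$(\xi\cdot e)^2\le C\,E(R_e)\,\langle\xi+\nabla\chi,\xi+\nabla\chi\rangle.$$

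Minimizing over $\chi$ shows that $q$ is positive definite.

*Lower bound.* Take $g\in C_c^\infty(\mathbb R^2)$ and bounded stationary $\chi_1,\chi_2$. Let $u_\varepsilon$ be the interpolation, on the mesh of size $\varepsilon$, of $g+\varepsilon\sum_i(\partial_ig)\chi_i^\varepsilon$. Uniformly in space,

$$u_\varepsilon\to g,\qquad\nabla u_\varepsilon=\sum_i(\partial_ig)(\hat e_i+\nabla\chi_i)^\varepsilon+O(\varepsilon).$$

By the ergodic theorem, the energy of $u_\varepsilon$ converges to

$$\sum_{i,j}\langle\hat e_i+\nabla\chi_i,\hat e_j+\nabla\chi_j\rangle\int\partial_ig\,\partial_jg.$$

Let $\hat e_i+\nabla\chi_i\to v_i$ and optimize over a countable dense set of $g$. This shows that $\liminf V_\varepsilon$ is at least (4.5).

*Upper bound.* Now let $u_\varepsilon$ be the rescaled maximizer for $V_\varepsilon$, with mean zero on the unit square. Its energy equals $V_\varepsilon$, which is bounded by (4.4). Take a sequence realizing $\limsup V_\varepsilon$. By (4.4), Rellich's theorem and $\alpha'<\beta$, we may assume that $u_\varepsilon\to u$ weakly in $W^{1,p_0}_{\rm loc}$ and strongly in $L^{2\alpha'}_{\rm loc}$.

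The fields $\varepsilon\nabla u_\varepsilon$ tend to zero in $L^{p_0}_{\rm loc}$. They are also bounded in $L^{2\beta}_{\rm loc}$, because $u_\varepsilon$ is bounded there and is affine on the mesh triangles. Hence $\varepsilon\nabla u_\varepsilon\to0$ in $L^{2\alpha'}_{\rm loc}$.

Let $\zeta=(\zeta_1,\zeta_2)$ be smooth and compactly supported. The gradient of the interpolation of $\zeta_iu_\varepsilon$ equals

$$\zeta_i\nabla u_\varepsilon+u_\varepsilon\nabla\zeta_i+O\big(\varepsilon(|u_\varepsilon|+|\nabla u_\varepsilon|)\big).$$

By the ergodic theorem, $J_i^\varepsilon\to q\hat e_i$ weakly in $L^{2\alpha/(\alpha+1)}_{\rm loc}$. Thus (4.6) gives

$$\int\zeta_i\,J_i^\varepsilon\cdot\nabla u_\varepsilon=-\int u_\varepsilon\,\nabla\zeta_i\cdot J_i^\varepsilon+o(1)\longrightarrow\int\zeta_i\,\nabla u\cdot q\hat e_i.$$

With $w_\varepsilon:=\sum_i\zeta_iv_i^\varepsilon$, it follows that

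$$\int\nabla u_\varepsilon\cdot A^\varepsilon\nabla u_\varepsilon\ge2\int\nabla u_\varepsilon\cdot A^\varepsilon w_\varepsilon-\int w_\varepsilon\cdot A^\varepsilon w_\varepsilon\longrightarrow2\int\nabla u\cdot q\zeta-\int\zeta\cdot q\zeta.$$

Optimizing over $\zeta$, we find that $\nabla u\in L^2$ and that the lower limit of the energies is at least $\int\nabla u\cdot q\nabla u$. Since $\int fu_\varepsilon\to\int fu$, we conclude that $\limsup V_\varepsilon$ is at most (4.5). ∎

To combine the $D$ coordinates, we need to know that shift-invariant quantities do not depend on any single one of them.

**Lemma 4.6.** *Let $G$ be a shift-invariant random variable of the extended system. Up to null sets, $G$ is a function of the increments of $X$, is $\mathscr F$-measurable, and is invariant under $O(D)$.*

*Proof.* For a bounded random variable $F$, let $\bar F_n$ be the average of its shifts over $[-n,n]^2$. It converges in $L^2$ to the projection of $F$ onto the invariant functions.

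If $F$ is local, then $\mathrm{Var}(\bar F_n|X)=O(n^{-2})$, because the $\kappa$'s are conditionally independent. The projection of $F$ is therefore a function of $X$. By density, the same holds for every invariant function. (This is the ergodicity of the extension in [8, Lemma 3.2].)

Next let $F=F_0\,\mathrm e^{i\ell(\phi)}$, with $F_0$ bounded and $\mathscr F$-measurable and $\ell$ a finite combination of increments. Then $\bar F_n$ depends on $O(n^2)$ increments of $\phi$, with partial derivatives $O(n^{-2})$. Lemma 4.4, the Gaussian Poincaré inequality and (3.5) give

$$E_\mu\mathrm{Var}(\bar F_n|\mathscr F)=O(n^{-2}).$$

Such $F$ span a dense subspace of $L^2$, so every invariant function is $\mathscr F$-measurable.

Since $\mu$ is $O(D)$-invariant, the same holds with any direction in $\mathbb R^D$ in place of the first coordinate. Hence $G$ is almost surely unchanged by each reflection, and reflections generate $O(D)$. ∎

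*Proof of Theorem 2.3.* Let $\mathscr F_k$, $V_\varepsilon^k$ and $q^k$ be defined as above, with $X^k$ in the role of $\phi$ and with test function $f_k$. By Lemma 4.6, all the $q^k$ equal one $\mathscr I$-measurable matrix $q$, and $\mathscr I\subset\mathscr F_k$ up to null sets.

Write $\xi_k:=\int f_k(y)X^k(y/\varepsilon)\,dy$. The variables $\xi_j$ with $j\ne k$ are $\mathscr F_k$-measurable. So Lemma 4.4 gives

$$E_\mu\Big(\prod_{j\ge k}\mathrm e^{i\xi_j}\,\Big|\,\mathscr I\Big)=E_\mu\Big(\mathrm e^{-V_\varepsilon^k/2}\prod_{j>k}\mathrm e^{i\xi_j}\,\Big|\,\mathscr I\Big).$$

By Proposition 4.5 and bounded convergence, we may replace $V_\varepsilon^k$ by $(f_k,(-Q)^{-1}f_k)$ with an error that tends to zero almost surely. The resulting factor is $\mathscr I$-measurable and can be taken out of the expectation. Doing this for $k=1,\dots,D$ proves the theorem. ∎

## 5. Power counting for thin triangles

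This section proves Proposition 3.2. At each length scale, a configuration splits the hexagon into clusters of nearby vertices. We attach an integer $\Gamma$ to every such partition and bound it from below. We then show that the sum of these integers over all scales controls the volume of configurations.

### 5.1. Clusters and sheets

Let $\mathcal P$ be a partition of the vertices of $H_n$ into connected sets, called *clusters*. An edge is *long* if its endpoints lie in different clusters, and *short* otherwise. A triangle is *long* if it has a long edge. Declare two long triangles adjacent if they share a long edge, and call the resulting components *sheets*.

Let $K$, $\lambda$ and $\sigma$ be the numbers of clusters, long edges and sheets. Let $\rho$ be the largest number of edges in a forest made of edges of long triangles. Define

$$\Gamma(\mathcal P):=(D-1)(\rho-2\sigma)-(K-1).$$

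For a single spike, $\rho=6$, $\sigma=1$ and $K=2$, so $\Gamma=4D-5$.

**Lemma 5.1.** *Join a cluster to a sheet when they share a vertex. The resulting incidence graph is a tree.*

*Proof.* The graph is connected because $H_n$ is. Suppose that a cluster $P$ meets a sheet $\Sigma$. Consider the edge function that equals $\nabla_e1_P$ on the long edges of $\Sigma$ and vanishes on all other edges. It agrees with $\nabla1_P$ on every triangle of $\Sigma$ and vanishes on every other triangle. Since $H_n$ is simply connected, it is the gradient of a function $g$.

This function is constant on each cluster and on each sheet other than $\Sigma$, while $g-1_P$ is constant on $\Sigma$. So $P$ cannot be joined to another cluster meeting $\Sigma$ by a path that avoids $\Sigma$. Hence there are no cycles. ∎

**Lemma 5.2.** *For $n\ge n_0$ we have $\Gamma(\mathcal P)\ge\lambda/18$. If some edge at the origin is long, then also $\Gamma(\mathcal P)\ge4D-5$.*

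*Proof. Step 1: a grid with few long edges.* Put $h:=\lfloor n/2\rfloor\ge500D$. For $k$ modulo $h$, let $\Upsilon$ be the set of $x\in H_n$ for which $x_1$ or $x_2$ is congruent to $k-1$, $k$ or $k+1$. This set is connected. An edge lies in $\Upsilon$ for at most six values of $k$. We may therefore choose $k$ so that the number $m$ of long edges in $\Upsilon$ satisfies $m\le6\lambda/h$.

The complement of $\Upsilon$ consists of *cells*, which are intersections of $H_n$ with squares containing $h-3$ vertices per side. Cells have diameter less than $n$, and distinct cells are at distance at least four.

Merge all clusters that meet $\Upsilon$ into one *root* cluster. This gives a partition $\mathcal P'$ with

$$K'\ge K-m,\qquad\rho'\le\rho,\qquad\sigma'\ge\sigma-m.\tag{5.1}$$

The first two inequalities are clear. For the third, note that the merged clusters are connected in the incidence tree through sheets that contain long edges of $\Upsilon$. By Lemma 5.1, any other sheet meets at most one merged cluster, and so remains a sheet of $\mathcal P'$.

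*Step 2: a large forest.* We show that

$$\rho'\ge2\sigma'+K'-1.\tag{5.2}$$

Each non-root cluster of $\mathcal P'$ lies in one cell. Nonadjacent sides of $H_n$ are at distance at least $n$, so a cell touches at most two sides, which are then adjacent. For each cell we can thus choose three consecutive lattice directions $b'$, $b=b'+b''$, $b''$ such that the *upper neighbors* $w+b'$, $w+b$, $w+b''$ of every $w$ in the cell lie in $H_n$. For example, for the sides $x_1=n$ and $x_2=n$ take $b'=(-1,0)$ and $b''=(0,-1)$. For each cell, choose also a linear *height* that is injective on $\mathbb Z^2$ and positive on $b'$ and $b''$.

Let $w_P$ be the highest vertex of a non-root cluster $P$. The edges from $w_P$ to its upper neighbors are long, so the two triangles between them belong to one sheet $\Sigma(P)$. The cluster of $w_P+b$ is either the root or a cluster in the same cell with a higher top vertex. Iterating this step, we reach the root from $\Sigma(P)$ without visiting $P$. Hence $\Sigma(P)$ is the parent of $P$ in the rooted incidence tree.

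Every sheet $\Sigma$ meets at least two clusters, and so has a child. Choose a cell containing a child of $\Sigma$. Among the children in that cell, take the one whose top vertex $w$ is highest. The upper neighbors of $w$ are vertices of $\Sigma$ and cannot belong to a child. They therefore all lie in the parent cluster of $\Sigma$. It follows that

$$\{w+b',\,w+b\}\quad\text{and}\quad\{w+b'',\,w+b\}$$

are short edges of long triangles. We call them the *cap* of $\Sigma$.

Caps coming from different cells have no vertex in common. Within one cell, a cap edge determines $w$, so there are $2\sigma'$ distinct cap edges in all.

These edges contain no cycle. Otherwise, write the vertices of a cycle as $ib'+jb''$ and take a vertex $v$ that maximizes $i-j$. Its two edges in the cycle must be $\{v,v+b''\}$ and $\{v-b',v\}$. The first belongs to the cap with $w=v-b'$, which forces the second to be long. This is a contradiction, because cap edges are short.

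Finally, add the $K'-1$ long edges $\{w_P,w_P+b\}$. They form a tree on the set of clusters, while caps lie within clusters. The union is still a forest, which proves (5.2).

*Step 3: the first bound.* By (5.1) and (5.2), $\rho-2\sigma\ge K-1-3m$. By Lemma 5.1 we have $\sigma\le K-1$, and so $\rho-2\sigma\ge\rho-2(K-1)$. Combining these two bounds with weights $D-\frac43$ and $\frac13$ gives

$$\Gamma\ge(D-3)(K-1)+\tfrac13\rho-3Dm.$$

Planarity gives $\lambda\le3\rho$. Hence $\Gamma\ge\lambda/9-18D\lambda/h\ge\lambda/18$.

*Step 4: the second bound.* By Step 3 we may assume $\lambda<18(4D-5)$. Then $m=0$ and $\mathcal P'=\mathcal P$. If an edge at the origin is long, some non-root cluster lies in a cell within distance one of the origin. This cell does not touch the boundary of $H_n$.

Let $w$ be the lowest vertex among the non-root clusters in this cell. The vertices $w-b'$, $w-b$, $w-b''$ belong to the root. They are not incident to the forest of Step 2, because forest vertices coming from this cell are at least as high as $w$, and those from other cells are too far away. Joining them to $w$ enlarges the forest by three long edges. Thus $\rho-2\sigma\ge K+2$, and

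$$\Gamma\ge(D-2)(K-1)+3(D-1)\ge4D-5.\qquad∎$$

### 5.2. Volume of a sector

For a configuration $X$ on $H_n$ and $s=0,1,2,\dots$, let $\mathcal P_s$ be the partition into components of the edges with $t_e\le s$. Let $\tau_e$ be the least $s$ for which $e$ is short in $\mathcal P_s$. Then $e$ is long in $\mathcal P_s$ exactly when $\tau_e>s$, so $\tau=(\tau_e)$ determines all the partitions. We have

$$1\le\tau_e\le t_e\le\tau_e+C\log n,\qquad|\nabla_eX|\le Cn^2\mathrm e^{\tau_e},\tag{5.3}$$

and $|\nabla_eX|\ge c\,\mathrm e^{\tau_e}$ whenever $\tau_e\ge3$. A *sector* is the set of configurations with $X_0=0$ and a given $\tau$.

**Lemma 5.3.** *For $M\ge1$, the part of a sector on which all $a_T\le M$ has volume at most*

$$(Mn)^{Cn^2}\exp\Big\{-\sum_{s\ge0}\Gamma(\mathcal P_s)\Big\}.$$

*Proof.* In this proof $B$ denotes factors of the form $(Mn)^C$. Put $\tau_T:=\max_{e\subset T}\tau_e$ and $\hat\tau_e:=\max_{T\supset e}\tau_T$. Choose three spanning trees:

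- $F^*$, of maximal $\tau$-weight, in the dual graph whose vertices are the triangles of $H_n$;
- $\hat F$, of maximal $\hat\tau$-weight, in $H_n$;
- $F$, of minimal $\tau$-weight, in $H_n$.

In a maximal spanning tree, the edges of weight greater than $s$ form a maximal forest among all such edges. The analogous statement holds for a minimal tree and weights at most $s$. Summing over $s$ gives

$$\sum_T\tau_T-\sum_{e\in F^*}\tau_e=\sum_s\sigma_s,\qquad\sum_{e\in\hat F}\hat\tau_e=\sum_s\rho_s,\qquad\sum_{e\in F}\tau_e=\sum_s(K_s-1),\tag{5.4}$$

where the subscript $s$ refers to $\mathcal P_s$.

Let $\omega_T$ be the line through the origin parallel to the longest side of $X(T)$. Since $a_T\le M$,

$$\mathrm{dist}(\nabla_eX,\omega_T)\le B\mathrm e^{-\tau_T},\qquad e\subset T.\tag{5.5}$$

For $\tau_T\le2$ this follows from (5.3) instead. If $T$ and $T'$ share $e$, comparison of both lines with $\nabla_eX$ yields

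$$\angle(\omega_T,\omega_{T'})\le B\mathrm e^{-2\tau_e},\tag{5.6}$$

a bound that is trivial when $\tau_e\le2$.

Replace $\omega_T$ by the nearest point $\bar\omega_T$ of a fixed maximal $\mathrm e^{-2\tau_T}$-separated subset of projective space. Since $|\nabla_eX|\le B\mathrm e^{\tau_T}$ for $e\subset T$, both (5.5) and (5.6) remain valid for $\bar\omega$.

We count the possible families $(\bar\omega_T)$ by moving along $F^*$. The first triangle $T$ allows at most $C\mathrm e^{2(D-1)\tau_T}$ choices. Each later triangle $T$, entered through $e$, allows at most $B\mathrm e^{2(D-1)(\tau_T-\tau_e)}$ choices, by (5.6). By (5.4), the number of families is at most

$$B^{n^2}\exp\Big\{2(D-1)\sum_s\sigma_s\Big\}.\tag{5.7}$$

Fix one family. There is a unit vector $z$ whose inner product with a unit vector of each $\bar\omega_T$ has absolute value at least $cn^{-2}$, since a uniformly random $z$ has this property with positive probability. Then $\bar\omega_T$ is spanned by $z+w_T$, where $w_T\perp z$ and $|w_T|\le B$.

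Write $X=uz+W$ with $W\perp z$. For each edge $e$, choose $T\supset e$ with $\tau_T=\hat\tau_e$. By (5.5) and (5.3),

$$|\nabla_eW-w_T\nabla_eu|\le B\mathrm e^{-\hat\tau_e},\qquad|\nabla_eu|\le B\mathrm e^{\tau_e}.$$

Integrate first over $W$, using its increments on $\hat F$ as coordinates. Then integrate over $u$, using its increments on $F$. By (5.4), the volume is at most

$$B^{n^2}\exp\Big\{-(D-1)\sum_s\rho_s+\sum_s(K_s-1)\Big\}.$$

Multiplying by (5.7) finishes the proof. ∎

*Proof of Proposition 3.2.* Split a sector according to the integer $M\ge1$ with $M-1\le\max_Ta_T<M$. On this part the Boltzmann weight is at most $\mathrm e^{1-M}$. Summing Lemma 5.3 over $M$, we see that the sector has $\nu_n$-measure at most

$$\exp\Big\{Cn^3-\sum_s\Gamma(\mathcal P_s)\Big\}.$$

An edge $e'$ is long in exactly $\tau_{e'}$ of the partitions. Lemma 5.2 therefore bounds $\sum_s\Gamma(\mathcal P_s)$ from below by both $(4D-5)\tau_e$ and $\frac1{18}\sum_{e'}\tau_{e'}$. Taking a convex combination,

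$$\sum_s\Gamma(\mathcal P_s)\ge p\tau_e+2\theta\sum_{e'}\tau_{e'},\qquad\theta:=\frac1{36}\Big(1-\frac p{4D-5}\Big).$$

By (5.3), replacing $t$ by $\tau$ in $pt_e+\theta\Theta_n$ changes it by at most $Cn^2\log n$. Hence

$$\nu_n\big(\mathrm e^{pt_e+\theta\Theta_n}\big)\le \mathrm e^{Cn^3}\sum_\tau\exp\Big\{-\theta\sum_{e'}\tau_{e'}\Big\}\le \mathrm e^{Cn^3}C^{n^2}.\qquad∎$$

## 6. Discussion and open problems

We have not shown that the infinite-volume area measure is unique. Gaussian mixtures can have several phases at zero tilt [7], so uniqueness would have to use more about the area than the representation (3.1). If the limit were unique and ergodic, the symmetry of the triangular lattice would make $q$ a deterministic multiple of the identity in equilateral coordinates. A related question is whether the mean square size divided by $\log N$ converges. Theorem 2.2 only bounds this ratio above and below.

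A second problem concerns surfaces stretched over a large planar frame. The transverse coordinates are then still conditionally centered Gaussians, but the two in-plane coordinates are not centered. The comparison (3.6) uses centering for every coordinate, so Lemma 3.1 would need a new proof.

Finally, one may ask for which triangulations the partition function is finite. The proof of Lemma 5.3 does not use the regularity of the lattice, whereas Lemma 5.2 does, and by [2] some restriction is necessary. It would be interesting to have an exact combinatorial criterion.

## References

[1] S. Adams, S. Buchholz, R. Kotecký and S. Müller. Cauchy–Born rule from microscopic models with non-convex potentials. arXiv:1910.13564.

[2] J. Ambjørn, B. Durhuus and J. Fröhlich. Diseases of triangulated random surface models, and possible cures. *Nucl. Phys. B* **257** (1985) 433–449.

[3] S. Armstrong and W. Wu. The scaling limit of the continuous solid-on-solid model. Preprint (2023).

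[4] P. Austing and J. F. Wheater. The convergence of Yang–Mills integrals. *JHEP* **02** (2001) 028.

[5] P. Bella, B. Fehrman and F. Otto. A Liouville theorem for elliptic systems with degenerate ergodic coefficients. *Ann. Appl. Probab.* **28** (2018) 1379–1422.

[6] A. Billoire, D. J. Gross and E. Marinari. Simulating random surfaces. *Phys. Lett. B* **139** (1984) 75.

[7] M. Biskup and R. Kotecký. Phase coexistence of gradient Gibbs states. *Probab. Theory Related Fields* **139** (2007) 1–39.

[8] M. Biskup and H. Spohn. Scaling limit for a class of gradient fields with nonconvex potentials. *Ann. Probab.* **39** (2011) 224–251.

[9] S. Buchholz, C. Cotar and F. Schweiger. Gradient Gibbs measures with non-convex potentials and the universality class of the Gaussian free field. arXiv:2608.14526.

[10] A. Chiarini and J.-D. Deuschel. Invariance principle for symmetric diffusions in a degenerate and unbounded stationary and ergodic random medium. *Ann. Inst. Henri Poincaré Probab. Stat.* **52** (2016) 1535–1563.

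[11] B. Durhuus and T. Jonsson. On subdivision invariant actions for random surfaces. arXiv:hep-th/9209094.

[12] G. Giacomin, S. Olla and H. Spohn. Equilibrium fluctuations for $\nabla\varphi$ interface model. *Ann. Probab.* **29** (2001) 1138–1172.

[13] D. J. Gross. The size of random surfaces. *Phys. Lett. B* **138** (1984) 185.

[14] K. Hepp. Proof of the Bogoliubov–Parasiuk theorem on renormalization. *Comm. Math. Phys.* **2** (1966) 301–326.

[15] V. V. Jikov, S. M. Kozlov and O. A. Oleinik. *Homogenization of Differential Operators and Integral Functionals.* Springer, 1994.

[16] A. Naddaf and T. Spencer. On homogenization and scaling limit of some gradient perturbations of a massless free field. *Comm. Math. Phys.* **183** (1997) 55–84.

[17] D. Ruelle. Superstable interactions in classical statistical mechanics. *Comm. Math. Phys.* **18** (1970) 127–159.
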